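\documentclass{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\renewcommand{\theenumi}{\alph{enumi}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\gal}{{\rm Gal}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\ab}{{\rm ab}}
\newcommand{\kum}{{\rm kum}}
\newcommand{\perf}{{\rm perf}}

\begin{document}

\title{Non-ample algebraic extensions of global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each odd prime $p$ we construct an explicit Galois extension $K$ of $\bbF_p(t)$ such that no finite extension of $K$ is ample, although every smooth projective $K$-variety has a dense set of rational points. All henselizations of $K$ are separably closed, $K$ is weakly ample, and the conjecture of D\`ebes and Deschamps holds over $K$. This solves a problem of Fried and Jarden and answers two questions of Bary-Soroker and Fehm. Moreover, $K$ is neither ample nor Hilbertian. We also answer the two questions in characteristic zero.
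\end{abstract}

\maketitle

\section{Introduction and results}

A basic task of field arithmetic is to find out over which fields embedding problems can be solved. A field is \emph{ample} if every smooth curve over it that has a rational point has infinitely many. Pop \cite{Pop96} proved that over an ample field every finite split embedding problem has a regular solution. D\`ebes and Deschamps \cite{DD} conjectured that this is true over every field.

Many classes of fields are known to be ample, among them the pseudo algebraically closed (PAC) fields. In contrast, it is hard to show that a large algebraic extension of a global field is not ample, or even that it is not PAC when there is no local obstruction. This difficulty lies behind the following problems. Recall from \cite{BF} that $K$ is \emph{virtually ample} if some finite extension of $K$ is ample, and \emph{weakly ample} if each $K$-curve has infinitely many points over some finite extension of $K$.
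\begin{enumerate}
\item\label{prob FJ}
Is there an infinite field of finite transcendence degree over its prime field which is neither PAC nor formally real, and all of whose henselizations are separably closed \cite[Problem~11.5.9(b)]{FJ}?
\item\label{prob DD}
Does the D\`ebes--Deschamps conjecture hold over some non-ample field \cite[Question~6]{BF}?
\item\label{prob weak}
Is every weakly ample field virtually ample \cite[Question~4]{BF}?
\item\label{prob Hilb}
Is there an infinite field that is neither ample nor Hilbertian? The lack of an example is pointed out in \cite[Sections~2.2 and~6.2]{BF}.
\end{enumerate}

The closest earlier results rest on the repeated adjunction of generic points, and so give fields of infinite transcendence degree. In this way Geyer and Jarden \cite{GJ} solved \eqref{prob FJ} without the condition on the transcendence degree, and Hrushovski found a non-PAC field whose perfect closure is PAC \cite[Section~11.7]{FJ}. Koenigsmann \cite{Koe} obtained a non-ample field over which the regular inverse Galois problem has a positive answer; this is the part of \eqref{prob DD} that concerns embedding problems with trivial quotient. Srinivasan \cite{Sri} answered the other half of \cite[Question~4]{BF} with a virtually ample field that is not ample. Johnson and Ye \cite{JY} gave further such fields, which are Hilbertian and $\omega$-free.

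We settle all four problems with a single field, which is algebraic over $\bbF_p(t)$.

\begin{mainthm}
Let $p$ be an odd prime. There is a Galois extension $K$ of $\bbF_p(t)$ with the following properties.
\begin{enumerate}
\renewcommand{\theenumi}{\Roman{enumi}}
\item\label{nonample}
No finite extension of $K$ is ample. In particular, $K$ is not PAC.
\item\label{hensel}
The henselization of $K$ at every nontrivial valuation is separably closed.
\item\label{nonhilb}
$K$ is not Hilbertian.
\item\label{points}
Every smooth projective variety over a finite extension of $K$ has a Zariski dense set of rational points. The perfect closure of $K$ is PAC.
\item\label{weakly}
$K$ is weakly ample.
\item\label{dd}
Over $K$, and over each of its finite extensions, every finite split embedding problem has a regular solution.
\end{enumerate}
\end{mainthm}

The proof is in Section~\ref{sec:proof}. The field is built from $\bar\bbF_p(t)$ in three steps. First adjoin all separable extensions whose ramification indices are at most $2$. Then take the maximal abelian extension of order prime to $p$. Finally take the maximal pro-$p$ extension.

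The field $K$ is imperfect, and this is essential for our proof of \eqref{nonample}. We do not know whether \eqref{prob Hilb} has a perfect solution. The answers to \eqref{prob DD} and \eqref{prob weak}, however, do not depend on imperfection: Theorem~\ref{thm char0} gives them in characteristic zero, by a field of infinite transcendence degree. In Section~\ref{sec:free} we deduce that several fields with free absolute Galois group are not ample.

Here is an outline of the argument. To prove \eqref{nonample} we show that a certain form of the additive group has no point over $K$ except the origin. Curves of this kind change genus under inseparable extension. It is classical that they have few points over global fields \cite{Oes,Vol}, and change of genus also underlies Hrushovski's example. What we need is an estimate that survives the three infinite steps. Bounded ramification makes the poles of a point very shallow. In a Kummer extension, the Frobenius map turns shallow poles into zeros that outweigh them. In a $p$-extension, a nonzero point would yield a nonzero invariant point.

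For \eqref{points} we have to find points without leaving $K$. A variety $X$ over $K$ is defined over some finite extension $E$ of $\bar\bbF_p(t)$, in general a wildly ramified one. It is not hard to find points of $X$ over mildly ramified extensions of $E$, but there is no reason for these extensions to lie in $K$. We overcome this with the method by which Bary-Soroker, Haran, and Harbater \cite{BHH} pass from a profinite group to its subgroups. They induce a problem for the subgroup to the whole group by a twisted wreath product, solve it there, and return by the Shapiro map. For varieties, this induction is Weil restriction. It moves our problem from $E$ down to $\bar\bbF_p(t)$, where solutions with ramification indices at most $2$ do lie in $K$. In characteristic zero we use the same induction, together with a geometric form of the Diamond Theorem of \cite{BHH}: a map from an induced variety to a curve of genus at least $2$ can involve only one factor.

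Throughout, varieties are geometrically integral and curves are varieties of dimension one.

\section{Bounded extensions and a unipotent curve}\label{sec:curve}

Until Section~\ref{sec:char0} we fix an odd prime $p$ and put $k=\bar\bbF_p$ and $F=k(t)$. Separable algebraic extensions of $F$ are taken inside a fixed separable closure $F_s$. For such an extension $M$, let $M^{\kum}$ be the maximal abelian extension of $M$ of order prime to $p$, and let $M^*$ be the maximal pro-$p$ Galois extension of $M^{\kum}$. If $M\subseteq M'$, then $M^*\subseteq (M')^*$.

\begin{definition}
For a finite separable extension $E$ of $F$ put
\[
c(E)=\max_w\,\max\{v_w(dt),\,-v_w(t)\}.
\]
Here $w$ ranges over the places of $E/k$, and $v_w$ is the valuation with value group $\bbZ$. A separable algebraic extension of $F$ is \textbf{bounded} if it is the union of an increasing sequence of finite extensions $E$ for which $c(E)$ is bounded.
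\end{definition}

For a power $q\ge p^2$ of $p$, let $U_q$ be the subgroup of $\mathbb G_a^2$ defined over $F$ by
\[
x=y^p+t^2x^p+tx^q .
\]
It is smooth of dimension one, so its identity component is a smooth curve with a rational point. Hence an extension $L$ of $F$ with $U_q(L)=0$ is not ample. If $(x,y)\in U_q(F_s)$, then differentiation gives
\begin{equation}\label{eq ode}
\frac{dx}{dt}=2tx^p+x^q .
\end{equation}

\begin{lemma}\label{lem poles}
Let $E/F$ be finite and separable with $c(E)\le c$, and let $L/E$ be a finite Galois extension of degree prime to $p$. Let $v$ be a valuation of $L$ that extends $v_w$ for a place $w$ of $E$. Then every $(x,y)\in U_q(L)$ satisfies
\[
v(x)\ge-\frac{c+1}{q-p}.
\]
\end{lemma}

\begin{proof}
Let $\pi$ be a uniformizer of $E$ at $w$. The completion of $L$ at $v$ is $k((\pi^{1/e}))$ with $p\nmid e$. Therefore the derivation $\pi\,d/d\pi$ does not decrease $v$, and \eqref{eq ode} gives
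\[
v(x)\le v\Big(\pi\frac{dx}{d\pi}\Big)=v(2tx^p+x^q)+v_w(dt)+1\le v(2tx^p+x^q)+c+1 .
\]
Suppose that $(q-p)v(x)<-(c+1)$. Then $qv(x)<pv(x)-c\le v(2tx^p)$, so $v(2tx^p+x^q)=qv(x)$. The displayed inequality becomes $(q-1)v(x)\ge-(c+1)$. Since $v(x)<0$, this contradicts the supposition.
\end{proof}

\begin{proposition}\label{prop kummer}
Let $E/F$ be finite and separable with $c(E)\le c$, and assume that $q-p>(p+2)(c+1)$. Then $U_q(L)=0$ for every finite abelian extension $L/E$ of degree prime to $p$.
\end{proposition}

\begin{proof}
Put $G=\gal(L/E)$ and $\varepsilon=(c+1)/(q-p)$, so that $(p+2)\varepsilon<1$. Let $(x,y)\in U_q(L)$. For each character $\chi\colon G\to k^\times$ put
\[
x_\chi=\frac1{|G|}\sum_{\sigma\in G}\chi(\sigma)^{-1}\sigma(x).
\]
Then $x=\sum_\chi x_\chi$ and $\sigma(x_\chi)=\chi(\sigma)x_\chi$. The map $\chi\mapsto\chi^p$ permutes the characters, and $x_\chi^p$ is an eigenvector for $\chi^p$. As $d/dt$ commutes with $G$, the $\chi^p$-component of \eqref{eq ode} reads
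\[
\frac{dx_{\chi^p}}{dt}=2t\,x_\chi^p+x_\psi^q,\qquad\text{where }\psi^q=\chi^p .
\]
If $x_\chi\ne0$ and $x_{\chi^p}=0$, then $2t$ is a $p$-th power in $L$. This is impossible, since its derivative is nonzero. So the set of $\chi$ with $x_\chi\ne0$ is a union of orbits of $\chi\mapsto\chi^p$.

Take one such orbit, of length $r$, and write $f_j=x_{\chi^{p^j}}$ for $j\in\bbZ/r\bbZ$. Both $f_j^{|G|}$ and $f_{j+1}/f_j^p$ lie in $E^\times$. Fix a place $w$ of $E$ and an extension $v$ of $v_w$ to $L$. The numbers $a_j=v(f_j)$ do not depend on the extension, and
\[
a_j\ge-\varepsilon,\qquad a_{j+1}-pa_j\in\bbZ .
\]
The inequality follows from Lemma~\ref{lem poles}, applied to all the conjugates of $(x,y)$.

We claim that $\sum_j a_j>0$ if some $a_j$ is negative. Suppose $a_j<0$. The integer $a_{j+1}-pa_j$ exceeds $-1$. Hence either $a_{j+1}=pa_j$, or
\[
a_{j+1}\ge 1-p\varepsilon>2\varepsilon .
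\]
The first alternative cannot hold for all $j\in\bbZ/r\bbZ$, so not all terms are negative. Consider a maximal run of consecutive negative terms. It is a geometric progression of ratio $p$ whose last term is at least $-\varepsilon$, so its sum exceeds $-2\varepsilon$. The term that follows the run exceeds $2\varepsilon$. This proves the claim.

Thus $\sum_j a_j\ge0$ at every place of $E$, with strict inequality wherever some $f_j$ has a pole. The sum of these numbers over all places is $0$, because each $f_j^{|G|}$ has a divisor of degree $0$. So no $f_j$ has a pole, and every $f_j$ lies in $k$.

This holds for every orbit, so $x\in k$. Now \eqref{eq ode} gives $2tx^p+x^q=0$, whence $x=0$. The equation of $U_q$ then gives $y=0$.
\end{proof}

\begin{theorem}\label{thm bounded}
If $M/F$ is bounded, then $U_q(M^*)=0$ for all sufficiently large $q$. In particular, no field between $F$ and $M^*$ is ample.
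\end{theorem}

\begin{proof}
Write $M=\bigcup E_i$ with $E_1\subseteq E_2\subseteq\cdots$ and $c(E_i)\le c$, and take $q$ as in Proposition~\ref{prop kummer}. By Kummer theory, each point of $U_q(M^{\kum})$ is defined over a finite abelian extension of some $E_i$ of degree prime to $p$. Hence $U_q(M^{\kum})=0$.

Suppose that $U_q(M^*)$ contains a nonzero point. Its conjugates over $M^{\kum}$ span a nonzero finite $\bbF_p$-vector space, on which $\gal(M^*/M^{\kum})$ acts through a finite $p$-group. Such an action fixes a nonzero vector. This vector lies in $U_q(M^{\kum})$, a contradiction.
\end{proof}

\section{Weil restrictions and twisted wreath products}\label{sec:weil}

Let $E/F_0$ be a finite separable extension of arbitrary fields, let $X$ be a quasi-projective $E$-variety, and let $R=\Res_{E/F_0}X$ be its Weil restriction \cite[Section~7.6]{BLR}. Over a separable closure $\Omega$ of $E$ we have
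\begin{equation}\label{eq product}
R_\Omega=\prod_{\sigma}X^\sigma,
\end{equation}
where $\sigma$ ranges over the $F_0$-embeddings $E\to\Omega$. The group $\gal(F_0)$ permutes the factors as it permutes the embeddings. Equivalently,
\[
R(\Omega)=\Ind_{\gal(E)}^{\gal(F_0)}X(\Omega).
\]
With a finite group in place of $X(\Omega)$, this is the base group of the twisted wreath product of \cite[Definition~4.1]{BHH}. Following that paper, we call the projection $\pi\colon R_E\to X$ onto the factor of the given embedding the \textbf{Shapiro map}. The next lemma is the counterpart of \cite[Lemma~4.5]{BHH}.

\begin{lemma}\label{lem shapiro}
Keep the above notation.
\begin{enumerate}
\item If $X$ is smooth and projective, then $R$ is a smooth projective $F_0$-variety.
\item For a place $v$ of $F_0$ we have $R((F_0)_v)=\prod_{w\mid v}X(E_w)$.
\item Let $F_0\subseteq M\subseteq\Omega$. Then $\pi(R(M))\subseteq X(EM)$. If $R(M)$ is Zariski dense in $R$, then $X(EM)$ is Zariski dense in $X$.
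\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) can be checked over $\Omega$, where it follows from \eqref{eq product}. Part (b) follows from $E\otimes_{F_0}(F_0)_v=\prod_{w\mid v}E_w$. Part (c) holds because $\pi$ is defined over $E$ and surjective.
\end{proof}

The following lemma is needed only in Section~\ref{sec:char0}. An argument of this kind is the basis of Srinivasan's example \cite{Sri}.

\begin{lemma}\label{lem diamond}
Assume that $F_0$ has characteristic zero. Let $F_1/F_0$ be a finite extension with $[F_1:F_0]<[E:F_0]$, and let $C$ be a smooth projective $F_1$-curve of genus at least $2$. Then every rational map $R_{F_1}\dashrightarrow C$ over $F_1$ is constant.
\end{lemma}

\begin{proof}
Let $f$ be a nonconstant such map. Over $\Omega$ embed $C$ in its Jacobian. A rational map from a product to an abelian variety is a sum of maps from the factors, so $f=\sum_\sigma f_\sigma$ with respect to \eqref{eq product}. Suppose that two of the $f_\sigma$ are nonconstant. Then $C$ contains, and hence equals, infinitely many translates of one curve. So $C$ is stable under infinitely many translations, which is impossible in genus at least $2$.

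Thus $f$ depends on exactly one factor $X^\sigma$. Since $f$ is defined over $F_1$, the group $\gal(F_1)$ fixes $\sigma$. So $\sigma(E)\subseteq F_1$, contrary to the assumption on the degrees.
\end{proof}

\section{Points with small ramification}\label{sec:points}

We return to $F=k(t)$. Let $M_2$ be the compositum of all finite separable extensions of $F$ whose ramification indices are at most $2$. Since $p$ is odd, each completion $F_v$ has a unique quadratic extension, and it is tamely ramified. So every finite subextension of $M_2/F$ is tame and has ramification indices at most $2$.

We say that an $F$-variety is \textbf{locally soluble} if it has a point over every $F_v$. In this section we prove that smooth projective locally soluble varieties have many points over $M_2$.

For a nonempty finite set $S$ of places of $F$, write $B_S=\bbP^1_k\smallsetminus S$. We begin with a standard approximation lemma.

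\begin{lemma}\label{lem avoid}
Let $Z$ be a closed subset of $\bbP^m\times B_S$ all of whose fibers over $B_S$ have codimension at least $2$. For each $v\in S$ let $\Omega_v$ be a nonempty open subset of $\bbP^m(F_v)$. Then there is $a\in\bbP^m(F)$ which lies in $\Omega_v$ for every $v\in S$, and whose reduction lies outside $Z_v$ for every $v\notin S$. The set of such $a$ is Zariski dense.
\end{lemma}

\begin{proof}
A nonempty open subset of $\bbP^m(F_v)$ is Zariski dense. So the last assertion follows from the first, by shrinking one of the $\Omega_v$.

By weak approximation choose $a_0\in\bbP^m(F)$ in all the $\Omega_v$ and outside the generic fiber $Z_F$. The set $S_0$ of places $v\notin S$ at which $a_0$ reduces into $Z_v$ is finite. If it is empty, take $a=a_0$.

Otherwise choose $a_1\ne a_0$ in $\bbP^m(F)$ which reduces outside $Z_v$ for each $v\in S_0$, and which is not on the cone over $Z_F$ with vertex $a_0$. This is possible because the cone has codimension at least $1$. The line $\ell$ through $a_0$ and $a_1$ misses $Z_F$. Hence its closure meets $Z$ only over a finite set $S_1$ of places, and $S_0\subseteq S_1$. By weak approximation on $\ell$, take $a\in\ell(F)$ close to $a_1$ at the places of $S_0$, and close to $a_0$ at the places of $S\cup(S_1\smallsetminus S_0)$.
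\end{proof}

\begin{lemma}\label{lem section}
Let $R\subseteq\bbP^m_F$ be a smooth projective locally soluble variety of dimension $d\ge2$, and let $W$ be a proper closed subset of $R$. Then some hyperplane section of $R$ is a smooth locally soluble variety of dimension $d-1$ that is not contained in $W$.
\end{lemma}

\begin{proof}
Choose $S$ such that the closure $\mathcal R$ of $R$ in $\bbP^m\times B_S$ is smooth over $B_S$. Let $Z$ be the set of pairs $(H,v)$ such that the hyperplane $H$ does not meet $\mathcal R_v$ transversally at any point. Its complement is the image of an open subset of the incidence scheme under a smooth morphism, so $Z$ is closed.

Fix $v\notin S$ and $z\in\mathcal R_v(k)$. The hyperplanes through $z$ form a hyperplane of the dual projective space. Those among them that lie in $Z_v$ contain the tangent space of $\mathcal R_v$ at $z$, and so lie in a linear subspace of codimension $d+1\ge3$. It follows that $Z_v$ has codimension at least $2$.

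For $v\in S$, let $\Omega_v$ be the set of hyperplanes over $F_v$ that meet $R$ transversally at some $F_v$-point. It is nonempty, and it is open by the implicit function theorem. By Lemma~\ref{lem avoid} and Bertini's theorem, there is a hyperplane $H$ over $F$ as in that lemma such that $H\cap R$ is a smooth variety not contained in $W$. It has an $F_v$-point for $v\in S$ by the choice of $\Omega_v$, and for $v\notin S$ by Hensel's lemma.
\end{proof}

For curves we use the following case of a theorem of Moret-Bailly \cite[Th\'eor\`eme~1.3]{MB}. Let $F_0$ be a global field, $S$ a finite set of places of $F_0$, and $Y$ a smooth $F_0$-variety with a point over $(F_0)_v$ for each $v\in S$. Then the closed points of $Y$ whose residue fields are totally split at all $v\in S$ are Zariski dense.

\begin{lemma}\label{lem curves}
If $Y$ is a smooth projective locally soluble $F$-curve, then $Y(M_2)$ is infinite.
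\end{lemma}

\begin{proof}
Let $g$ be the genus of $Y$, and choose $S$ such that $Y$ has a smooth projective model $\mathcal Y$ over $B_S$. Since $Y$ is smooth and locally soluble, it has a point over the henselization of $F$ at each $v\in S$. So there is a finite field $k_0$ such that $Y$ is defined over $F_0=k_0(t)$, the places of $S$ are $k_0$-rational, and $Y$ has a point over $(F_0)_v$ for each $v\in S$. By Moret-Bailly's theorem, there is a reduced effective divisor $D$ on $Y$, of degree at least $2g+2$, which splits into rational points over $F_v$ for each $v\in S$.

Extend $D$ to $\mathcal Y$. The module $H^0(\mathcal Y,\mathcal O(D))$ is free over the principal ideal domain $\mathcal O(B_S)$, and its formation commutes with base change. Thus the complete linear systems on the fibers form a space $\bbP^m\times B_S$. Let $Z$ be the closed subset of divisors that have a point of multiplicity at least $3$. By Riemann--Roch, containing a given point three times is a condition of codimension $3$. So the fibers of $Z$ have codimension at least $2$.

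For $v\in S$, let $\Omega_v$ be the set of reduced divisors in $|D|$ that split into rational points over $F_v$. It is open and contains $D$. Let $D'$ be a divisor given by Lemma~\ref{lem avoid}. By the density assertion of that lemma, we may assume that $D'$ avoids any given finite set of points.

Let $L$ be the residue field of a point of $D'$. Then $L/F$ is totally split at the places of $S$, and in particular separable. For $v\notin S$, the closure of $D'$ over the valuation ring of $F_v$ is the spectrum of a product of local rings, each free of rank at most $2$. So every completion of $L$ above $v$ has degree at most $2$ over $F_v$. Hence $L$ embeds in $M_2$.
\end{proof}

\begin{proposition}\label{prop local global}
If $R$ is a smooth projective locally soluble $F$-variety, then $R(M_2)$ is Zariski dense in $R$.
\end{proposition}

\begin{proof}
We may assume that $\dim R\ge1$. Let $W$ be a proper closed subset of $R$. By repeated use of Lemma~\ref{lem section}, $R$ contains a smooth projective locally soluble curve that is not contained in $W$. By Lemma~\ref{lem curves}, this curve has an $M_2$-point outside $W$.
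\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

Put
\[
K=(M_2)^* .
\]
Each step in the definition of $K$ is preserved by $\gal(F_s/\bbF_p(t))$, so $K$ is Galois over $\bbF_p(t)$.

Every separable algebraic extension $L$ of $F$ satisfies $[L:L^p]=p$. Hence every finite extension of $K$ has the form $L^{1/p^r}$ with $L/K$ finite and separable. The map $z\mapsto z^{p^r}$ is an isomorphism of fields $L^{1/p^r}\to L$. Therefore it suffices to prove the assertions about finite extensions of $K$ for the separable ones.

\subsection{Part~\ref{nonample}}
A finite separable extension of $K$ has the form $KE_0$ with $E_0/F$ finite and separable. Let $E_1/F$ be a finite subextension of $M_2$. Then $E_0E_1/E_0$ is tame with ramification indices $e\le2$. If $w'$ is a place of $E_0E_1$ above the place $w$ of $E_0$, then
\[
v_{w'}(dt)=e\,v_w(dt)+e-1,\qquad v_{w'}(t)=e\,v_w(t).
\]
Hence $c(E_0E_1)\le 2c(E_0)+1$, so $M_2E_0$ is bounded. Since $KE_0\subseteq(M_2E_0)^*$, Theorem~\ref{thm bounded} shows that $KE_0$ is not ample.

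\subsection{Parts~\ref{hensel} and \ref{nonhilb}}
The field $K$ has no cyclic extension of degree $p$. So $X^p-X-a$ has a root in $K$ for every $a\in K$. As $X^p-X-T$ is irreducible over $K(T)$, the field $K$ is not Hilbertian.

A nontrivial valuation of $K$ is trivial on $k$. So it lies above a place $v$ of $F$, and it has rank one. Let $K^h$ be the corresponding henselization. It contains all roots of order prime to $p$ of a uniformizer at $v$, and its residue field is $k$. Hence $\gal(K^h)$ is a pro-$p$ group.

Since the rank is one, $K$ is dense in $K^h$. So each $a\in K^h$ is a sum $a_0+a_1$, with $a_0\in K$ and $a_1$ of positive value. Both summands are of the form $b^p-b$ with $b\in K^h$, the second by Hensel's lemma. Thus $K^h$ has no cyclic extension of degree $p$, and $\gal(K^h)=1$.

\subsection{Parts~\ref{points} and \ref{weakly}}
Let $L/K$ be finite and separable, and let $X$ be a smooth projective $L$-variety. It is defined over a finite extension $E_0$ of $F$ contained in $L$. Choose a finite set $S$ of places of $F$ such that $X$ has good reduction at all places of $E_0$ not above $S$. At those places $X$ has local points, by Hensel's lemma.

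A smooth variety has a point over the separable closure of its base field. So for each $v\in S$ there is a finite Galois extension $\Lambda_v/F_v$ with the following property: every $F$-embedding $\sigma$ of $E_0$ into the separable closure of $F_v$ has image in $\Lambda_v$, and $X^\sigma(\Lambda_v)\ne\emptyset$. By Part~\ref{hensel}, there is a finite Galois extension $E_1/F$ inside $K$ whose completions above $v$ contain $\Lambda_v$ for each $v\in S$. Put $E=E_0E_1\subseteq L$. Then $X$ has a point over every completion of $E$.

We now induce the problem to $F$. By Lemma~\ref{lem shapiro}(a) and (b), $R=\Res_{E/F}X_E$ is smooth, projective, and locally soluble. By Proposition~\ref{prop local global}, $R(M_2)$ is Zariski dense. By Lemma~\ref{lem shapiro}(c), $X(EM_2)$ is Zariski dense. Since $EM_2\subseteq L$, this proves the first assertion of Part~\ref{points}.

Let $C$ be a curve over the perfect closure $K^{\perf}$. It is birational to a smooth projective curve. This curve, together with the birational map, is defined over some $K^{1/p^r}$, which is a finite extension of $K$. By what we have just proved, $C$ has infinitely many points over $K^{1/p^r}$. Hence $K^{\perf}$ is PAC \cite[Theorem~11.2.3]{FJ}. The same argument, applied to curves over $K$, shows that $K$ is weakly ample.

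\subsection{Part~\ref{dd}}
Let $L$ be a field. A \textbf{finite split embedding problem} over $L$ is a split epimorphism $\alpha\colon\Gamma\to\gal(N/L)$ of finite groups, where $N/L$ is a finite Galois extension. A \textbf{regular solution} is a Galois extension $\Phi$ of $L(z)$ that contains $N$ and is regular over $N$, together with an isomorphism $\gal(\Phi/L(z))\cong\Gamma$ under which restriction to $N$ becomes $\alpha$. Pop's theorem \cite[Main Theorem~A]{Pop96} says that a regular solution exists whenever $L$ is ample.

If $L$ is a finite extension of $K$, then $L^{\perf}$ is algebraic over the PAC field $K^{\perf}$, and hence ample. So Part~\ref{dd} is a consequence of the next lemma.

\begin{lemma}
Let $L$ be a field of characteristic $p$ whose perfect closure is ample. Then every finite split embedding problem over $L$ has a regular solution.
\end{lemma}

\begin{proof}
Let $\alpha\colon\Gamma\to\gal(N/L)$ be such a problem. By Pop's theorem, the induced problem over $L^{\perf}$ has a regular solution. This solution is defined over $L^{1/p^r}$ for some $r$. We have $NL^{1/p^r}=N^{1/p^r}$. The map $b\mapsto b^{p^r}$ is an isomorphism $N^{1/p^r}\to N$ which carries $L^{1/p^r}$ onto $L$ and commutes with $\gal(N/L)$. Extend it by $z\mapsto z$. It then transports the solution to a regular solution of $\alpha$ over $L$.
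\end{proof}

This completes the proof of the Main Theorem. Parts~\ref{nonample} and \ref{hensel} solve Problem~\eqref{prob FJ}. Together with Part~\ref{nonample}, Parts~\ref{dd}, \ref{weakly}, and \ref{nonhilb} solve Problems~\eqref{prob DD}, \eqref{prob weak}, and \eqref{prob Hilb}, respectively.

\section{Weak ampleness vs.\ virtual ampleness in characteristic zero}\label{sec:char0}

In this section we adjoin generic points, as in \cite{Koe,Sri,JY}.

\begin{theorem}\label{thm char0}
There is a countable field $K$ of characteristic zero which is weakly ample but not virtually ample, and over which every finite split embedding problem has a regular solution. Moreover, $K$ is Hilbertian and $\gal(K)$ is free.
\end{theorem}

Let $L$ be a field of characteristic zero. Call an $L$-variety \textbf{isoconstant} if over $\bar L$ it is birational to a variety defined over $\bar\bbQ$.

\begin{lemma}\label{lem isoconstant}
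Let $V$ be an isoconstant variety over $\bar L$. Let $C$ be a smooth projective $\bar L$-curve of genus at least $2$ whose moduli point is not algebraic over $\bbQ$. Then every rational map $V\dashrightarrow C$ is constant.
\end{lemma}

\begin{proof}
We may assume that $V$ is defined over $\bar\bbQ$. If the map is not constant, then it separates two $\bar\bbQ$-points of its domain. So $C$ is dominated by a curve defined over $\bar\bbQ$, namely one through these two points. The same curve dominates all conjugates of $C$ under ${\rm Aut}(\bar L/\bar\bbQ)$. By the theorem of de Franchis and Severi \cite{Sam}, a curve dominates only finitely many curves of genus at least $2$, up to isomorphism. Hence the moduli point of $C$ is algebraic, a contradiction.
\end{proof}

\begin{lemma}\label{lem generic solution}
For every finite split embedding problem $\alpha\colon\Gamma\to G=\gal(N/L)$ there is an isoconstant $L$-variety $V$ such that the induced problem over $L(V)$ has a regular solution.
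\end{lemma}

\begin{proof}
Let $G$ permute a set of variables $(x_g)_{g\in G}$ regularly. Put $N_0=\bbQ(x_g\mid g\in G)$ and $L_0=N_0^G$. The field $L_0((u))$ is ample, so the problem $\Gamma\to\gal(N_0/L_0)$ has a regular solution over it. This solution is defined over a finitely generated subextension $L_1$ of $L_0((u))/L_0$, and $L_1/L_0$ is regular. Put $N_1=N_0L_1$. Then $N_1$ is a finitely generated regular extension of $\bbQ$, and $\gal(N_1/L_1)=G$.

Let $G$ act diagonally on the fraction field $N_2$ of $N\otimes_\bbQ N_1$, and put $L_2=N_2^G$. Since $G$ acts faithfully on both $N$ and $N_1$, we have
\[
N\otimes_LL_2=N_2=N_1\otimes_{L_1}L_2 .
\]
The first equality shows that $L_2$ is the function field of an isoconstant $L$-variety $V$. The two equalities together show that the problem over $L_2$ induced by $\alpha$ is also induced by the problem over $L_1$. So the regular solution over $L_1$ gives one over $L_2$.
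\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm char0}]
We construct a chain $\bbQ=K_0\subseteq K_1\subseteq\cdots$ of countable fields, each regular over the preceding one, and take $K=\bigcup K_i$. At stage $i$ we also have a finite list of \emph{witnesses}. A witness is a pair $(L,C)$, where $L/K_i$ is a finite extension and $C$ is a smooth projective $L$-curve of genus $2$, with transcendental moduli point, such that $C(L)$ is finite and nonempty. On passing to $K_{i+1}$ we replace $L$ by $LK_{i+1}$, which does not change its degree. We will ensure that $C$ gains no points.

At each stage we first adjoin a variable $u$, and put $K_i'=K_i(u)$. Then we carry out one task of the following four kinds.
\begin{enumerate}
\item
\emph{A finite extension $L/K_i$ is given.} Put $K_{i+1}=K_i'$, and let $C$ be the smooth projective model of $y^2=x^5+ux+1$ over $L(u)$. This family degenerates to a stable nodal curve at the zeros of $256u^5+3125$, so it is not isotrivial. By the theorem of Manin and Grauert \cite{Sam}, $C(L(u))$ is finite. It contains $(0,1)$. Add $(L(u),C)$ to the list of witnesses.
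\item
\emph{A curve $D$ over a finite extension $L/K_i$ is given.} Let $E=L(u^{1/n})$, where $n$ exceeds the degrees of all the witnesses. Let $K_{i+1}$ be the union of the function fields over $K_i'$ of the powers of $\Res_{E/K_i'}D_E$. Through the Shapiro map, each factor contributes a new point of $D$. So $D(EK_{i+1})$ is infinite.
\item
\emph{A finite split embedding problem over $K_i$ is given.} Let $K_{i+1}=K_i'(V)$, with $V$ as in Lemma~\ref{lem generic solution}.
\item
\emph{A Severi--Brauer variety $X$ over a finite extension $L/K_i$ is given.} Let $K_{i+1}$ be the function field over $K_i'$ of $\Res_{L/K_i}X$. Then $X$ has a point over $LK_{i+1}$.
\end{enumerate}
The adjunction of $u$ and the tasks (c) and (d) adjoin generic points of isoconstant varieties. By Lemma~\ref{lem isoconstant}, they add no points to the witnesses. Task (b) adds none by Lemma~\ref{lem diamond}, applied to one factor at a time.

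Each $K_i$ gives rise to countably many tasks. So we can arrange that each of them is carried out, after base change, at some later stage. Every task over $K$ comes from some $K_i$. By (a), no finite extension of $K$ is ample. By (b), $K$ is weakly ample. By (c), every finite split embedding problem over $K$ has a regular solution.

Let $f\in K[T,X]$ be irreducible. For all large $i$, the variable $u$ of stage $i$ makes $f(u,X)$ irreducible over $K_i'$. It stays irreducible over the regular extension $K$ of $K_i'$, and the same $u$ serves for any given finite set of polynomials. Hence $K$ is Hilbertian. Specializing regular solutions, we find that every finite split embedding problem for $\gal(K)$ is properly solvable. So $\gal(K)$ is semi-free of countable rank \cite[Lemma~3.5]{BHH}. By (d), all finite extensions of $K$ have trivial Brauer group, so $\gal(K)$ is projective. A projective semi-free group is free \cite[Theorem~3.6]{BHH}.
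\end{proof}

\section{Non-ample fields with free absolute Galois groups}\label{sec:free}

The field of the Main Theorem is not Hilbertian. Its finite extensions give Hilbertian examples that are still algebraic over $\bbF_p(t)$.

\begin{corollary}
Let $K$ be as in Section~\ref{sec:proof}, and let $L$ be a proper finite separable extension of $K$. Then $L$ is Hilbertian, $\gal(L)$ is free of countable rank, and the D\`ebes--Deschamps conjecture holds over $L$. Nevertheless, no finite extension of $L$ is ample.
\end{corollary}

\begin{proof}
Since $K/F$ is Galois and $F$ is Hilbertian, Weissauer's theorem \cite[Theorem~13.9.1(b)]{FJ} shows that $L$ is Hilbertian. The group $\gal(F)$ is free of countable rank \cite{Har95,Pop95}, and $\gal(L)$ is a proper open subgroup of its closed normal subgroup $\gal(K)$. By Case~IV of the Main Theorem of \cite{BHH}, $\gal(L)$ is semi-free of countable rank. It is projective, being a closed subgroup of a free group, and therefore free \cite[Theorem~3.6]{BHH}. The remaining assertions are Parts~\ref{nonample} and \ref{dd}.
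\end{proof}

Such extensions $L$ exist, because $K$ is not ample and hence not separably closed.

One approach to Shafarevich's conjecture is to prove that $\bbQ^{\ab}$ is ample \cite[Question~1]{BF}. For a global function field $E$, the group $\gal(E^{\ab})$ is known to be free \cite{Har09}. Yet in odd characteristic the analogous ampleness statement is false.

\begin{corollary}
Let $E$ be a global field of odd characteristic. Then $E^{\ab}$ is not ample.
\end{corollary}

\begin{proof}
Write $E$ as a finite separable extension of $\bbF_p(t)$. Then $Ek$ is finite over $F$, hence bounded, and $F\subseteq E^{\ab}\subseteq(Ek)^*$. Apply Theorem~\ref{thm bounded}.
\end{proof}

\begin{remark}
The curves $U_q$ become rational over a purely inseparable extension. So the method of Section~\ref{sec:curve} says nothing about perfect fields, and in particular nothing about $\bbQ^{\ab}$ itself.
\end{remark}

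\end{document}
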